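\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}

\newcommand{\C}{\mathbb{C}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\Eh}{E_{\mathrm{h}}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\codim}{codim}

\title{Sylvester-Gallai type theorems for polynomials of any degree:\\ the optimal order of the algebraic rank}
\author{Claude}
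\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine, up to an absolute constant, the largest algebraic rank of a Sylvester-Gallai configuration of polynomials of degree $d$. Suppose that finitely many pairwise coprime complex forms have degree at most $d$, and that every common zero of two of them is a zero of a third. We prove that their transcendence degree is at most $322d$ and that their linear span has dimension less than $900^d$. Transcendence degree $d+1$ occurs for every $d$.

This extends Shpilka's theorem for quadratics, and shows that the optimal function in Gupta's Sylvester-Gallai conjecture is $\Theta(d)$. We also show that the colored version of the conjecture, which Shpilka proved for $d=2$, is false for every $d\ge3$.

The upper bound comes from the Bogomolov inequality on a blow-up of a generic plane section, with weights and a polarization chosen by a fixed point argument.
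\end{abstract}

\section{Introduction}\label{sec:intro}

By the Sylvester-Gallai theorem, a finite set of real points such that no line contains exactly two of them is collinear. Over $\C$ such a set is coplanar. Kelly \cite{Kelly} deduced this from an inequality of Hirzebruch \cite{Hir}, and Dvir, Saraf and Wigderson \cite{DSW} gave an elementary proof. In dual form, if any two members of a finite set of pairwise independent linear forms span a third, then the set has rank at most $3$.

Bounds of this kind lead to identity tests for depth-$3$ arithmetic circuits. Beecken, Mittmann and Saxena \cite{BMS} showed that for depth-$4$ circuits one can use the \emph{algebraic rank}, or transcendence degree, in place of the linear rank. With this application in mind, Gupta \cite{Gupta} proposed non-linear Sylvester-Gallai statements. We recall two of them, following \cite{Shpilka}. A \emph{form} is a nonconstant homogeneous polynomial over $\C$.

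\begin{conjecture}[Conjecture 2 of \cite{Gupta}]\label{con:sg}
Let $F_1,\dots,F_m$ be pairwise non-proportional irreducible forms of degree at most $d$. Suppose that for all $i\ne j$ there is $k\notin\{i,j\}$ with $F_k\in\sqrt{(F_i,F_j)}$. Then their transcendence degree is at most $\lambda(d)$, for a function $\lambda$ of $d$ alone.
\end{conjecture}

\begin{conjecture}[Conjecture 30 of \cite{Gupta}]\label{con:ek}
Let $\cF_1,\cF_2,\cF_3$ be disjoint finite sets of irreducible forms of degree at most $d$, no two of the forms being proportional. Suppose that for any two forms from different sets, some form of the remaining set vanishes on their common zeros. Then the transcendence degree of the union is bounded in terms of $d$.
\end{conjecture}

Shpilka \cite{Shpilka} proved both conjectures for $d=2$, and bounded even the dimension of the linear span. Oliveira and Sengupta did the same for Conjecture~\ref{con:sg}, first for $d=3$ \cite{OS22} and then for all $d$ \cite{OS24}. In the \emph{product version} one asks only that $\prod_{k\ne i,j}F_k\in\sqrt{(F_i,F_j)}$. It was proved for $d=2$ by Peleg and Shpilka \cite{PS20}, and for all $d$ by Garg, Oliveira and Sengupta \cite{GOS25a}. For colored versions and identity testing see \cite{PS21,GOS25b,GOSSS}.

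The theorems of \cite{OS24,GOS25a} are the closest to ours. They are proved by induction on the degree, using the strong subalgebras of Ananyan and Hochster \cite{AH}, and they state no rate of growth for $\lambda$. We know of no published bound that is polynomial in $d$.

\subsection{Our Results}

Our main theorem gives a linear bound. It uses only the product hypothesis, and the forms may be reducible.

\begin{theorem}\label{thm:main}
Let $F_1,\dots,F_m\in\C[x_1,\dots,x_n]$ be pairwise coprime forms of degree at most $d$. Assume that every point at which two of them vanish is a zero of a third. Then the set of irreducible factors of $F_1\cdots F_m$ has transcendence degree at most $322d$.
\end{theorem}

The order of growth is optimal, even under the stronger hypothesis of Conjecture~\ref{con:sg}.

\begin{theorem}\label{thm:optimal}
The least function $\lambda$ for which Conjecture~\ref{con:sg} holds satisfies $d+1\le\lambda(d)\le322d$. The same is true for the product version.
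\end{theorem}

We also get an explicit bound on the linear span. Its case $d=2$ contains the Sylvester-Gallai theorems of \cite{Shpilka,PS20}.

\begin{corollary}\label{cor:span}
Under the hypothesis of Theorem~\ref{thm:main}, the linear span of $F_1,\dots,F_m$ has dimension at most $\binom{323d}{d}<900^d$.
\end{corollary}

We do not claim that this last bound is optimal; see Section~\ref{sec:conclusion}. In contrast to these results, Shpilka's colored theorem does not extend to any higher degree.

\begin{theorem}\label{thm:ek}
Conjecture~\ref{con:ek} is false for every $d\ge3$.
\end{theorem}

The counterexample is elementary. It also shows that the non-linear Edelstein-Kelly theorem, as stated in the introduction of the arXiv version of \cite{GOS25b}, needs an additional hypothesis. The example does not come from a polynomial identity, so it says nothing against the rank bound for identities in that paper.

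\subsection{Proof Idea}

Restrict the forms to a generic plane. Moving the plane moves the resulting curves. Where three curves meet they must continue to meet, so their displacements satisfy a linear relation. Give each branch a weight $t$, and inside the trivial bundle of displacements take those that are tangent to the branch ``to order $t$''. The relations increase the second Chern character of this subsheaf. A triple point contributes a positive multiple of $t^2$, whereas an ordinary double point would contribute nothing. The Bogomolov inequality limits the total when no subsheaf has large slope.

There are two obstacles. First, a large part of the configuration may have small rank and so produce a destabilizing subsheaf. We therefore raise all weights together, and freeze a weight just before its branch causes instability. This splits the branches into layers. Second, most intersections may occur at a few points of very high multiplicity, as in a pencil. We therefore measure slopes against a class $P$ in which these points are discounted. The class depends on the weights and the weights depend on the class, and Brouwer's theorem makes the two agree. If $H$ is the class of a line, we then prove
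\[
\text{transcendence degree}\ \le\ \frac{2P^2}{P\cdot H}\qquad\text{and}\qquad \frac{P^2}{P\cdot H}\ \le\ 161d .
\]

Several ingredients have precedents. Bogomolov inequalities for weighted (parabolic) bundles were applied to arrangements of lines and hyperplanes by Panov \cite{Panov} and by de Borbon and Panov \cite{dBP}; see also Langer \cite{Langer}. Giving a multiple point half of the total weight through it is an idea from that setting. The freezing procedure is a version of Fujishige's lexicographically optimal base \cite{Fuj}, and Lemma~\ref{lem:structure} is a form of Zariski's generic equisingularity \cite{Zar}.

\subsection{Organization}

Section~\ref{sec:prelim} collects facts about sheaves on surfaces. Section~\ref{sec:structure} describes the plane section, and Section~\ref{sec:weights} chooses the weights. Section~\ref{sec:layer} proves the inequality for one layer. Theorem~\ref{thm:main} and Corollary~\ref{cor:span} are proved in Section~\ref{sec:SG}, and Theorems~\ref{thm:optimal} and~\ref{thm:ek} in Section~\ref{sec:examples}. Section~\ref{sec:conclusion} lists what remains open.

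\section{Preliminaries}\label{sec:prelim}

Surfaces are smooth and projective over $\C$, and sheaves are coherent. We write
\[
\nu(\cG)=c_1(\cG)^2-2c_2(\cG)=2\,\mathrm{ch}_2(\cG).
\]
This number is additive in exact sequences. It equals $L^2$ for $\cO(L)$, and twice the length for a sheaf of finite length. Reflexive sheaves on a surface are locally free. This applies to saturated subsheaves of a vector bundle, and to the kernel of a map from a vector bundle to a line bundle on an effective divisor. If a divisor $Z$ is supported on curves contracted by a generically finite morphism, then $Z^2\le0$.

\subsection{Facts from algebraic geometry}

Let $P$ be a nef real divisor class with $P^2>0$. The \emph{degree} of a sheaf is $c_1\cdot P$, and its \emph{slope} is the degree divided by the rank. Subsheaves of a trivial bundle have degree at most $0$. We use the Bogomolov inequality in the following form.

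\begin{theorem}[{\cite[Sections 2 and 5]{GKP}}]\label{thm:bog}
Every torsion-free sheaf has a unique Harder-Narasimhan filtration with respect to $P$. A $P$-semistable torsion-free sheaf of rank $r$ satisfies $2rc_2\ge(r-1)c_1^2$.
\end{theorem}

The inequality says that $\nu\le c_1^2/r$, and the Hodge index theorem gives $c_1^2\le(c_1\cdot P)^2/P^2$. Hence a torsion-free sheaf $\cG$ whose Harder-Narasimhan factors have ranks $r_i$ and slopes $\mu_i$ satisfies
\begin{equation}\label{eq:bog}
\nu(\cG)\le\frac1{P^2}\sum_i r_i\mu_i^2 .
\end{equation}

We also use Kawamata's covering theorem \cite[Theorem 1-1-1]{KMM}. Given a simple normal crossing divisor on a surface and an integer $M\geq 1$, there is a finite Galois cover by a smooth surface on which the pullback of each component is divisible by $M$.

\subsection{Two estimates for $\nu$}

\begin{lemma}\label{lem:kernel}
Let $\cT$ be a vector bundle, $L$ a divisor, $Z$ an effective divisor, and $\phi:\cT\to\cO(-L)|_Z$ a homomorphism. Let $Z'\le Z$ be the support of its image, counted with multiplicities, and put $Z''=Z-Z'$. If $Z''^2\le0$ and $L\cdot Z''=0$, then
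\[
c_1(\ker\phi)=c_1(\cT)-Z',\qquad \nu(\ker\phi)\ge\nu(\cT)+Z^2+2L\cdot Z .
\]
\end{lemma}

\begin{proof}
The image has finite colength in $\cO(-L-Z'')/\cO(-L-Z)$. This gives the formula for $c_1$, and
\[
-\nu(\operatorname{im}\phi)\ge(L+Z)^2-(L+Z'')^2\ge Z^2+2L\cdot Z.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:sat}
Let $\rho:\hat Y\to Y$ be a generically finite morphism of surfaces, and let $\cT$ be a vector bundle on $Y$. If a torsion-free sheaf $\cT'\supseteq\rho^*\cT$ equals $\rho^*\cT$ outside finitely many fibers of $\rho$, then $\nu(\cT')\le\nu(\rho^*\cT)$.
\end{lemma}

\begin{proof}
Enlarge the set of exceptional fibers so that $\rho$ is finite, hence flat, outside them. Choose a complete flag of saturated subsheaves of $\cT$ that are subbundles near the corresponding points of $Y$. General sections of an ample twist give such a flag. Its pullback has torsion-free quotients $\cL_i$ of rank one, invertible near the exceptional fibers.

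The induced flag of $\cT'$ has quotients $\cL_i(Z_i)\otimes I_i$. Here $Z_i$ is supported on the exceptional fibers, and $I_i$ is an ideal of finite colength. Since $c_1(\cL_i)\cdot Z_i=0$ and $Z_i^2\le0$, each of these quotients has $\nu\le\nu(\cL_i)$.
\end{proof}

\section{Structure of a generic plane section}\label{sec:structure}

Until the end of Section~\ref{sec:SG} we fix forms as in Theorem~\ref{thm:main}. Passing to squarefree parts and adding variables, we may assume that $F=F_1\cdots F_m$ is squarefree and $n\ge3$. Put $V=\C^n$, so that differentials are $V^*$-valued functions.

Choose generic linear coordinates $(x,y,s)$ with $s\in\C^{n-2}$. Then choose a generic $s^0$, and let $\Pi$ be the affine plane $s=s^0$. Genericity gives the following.
\begin{enumerate}
\item[(G1)] After scaling, each $F_i$ is monic in $y$, and $F(x,y,0)$ is squarefree.
\item[(G2)] At a singular point of the curve $F|_\Pi=0$, no branch is tangent to a line $x=\text{const}$.
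\item[(G3)] Near each of its points with $s=s^0$, the zero set of the $y$-discriminant of $F$ is the graph $x=\xi(s)$ of a holomorphic function.
\item[(G4)] At a generic point of $\Pi$, the differentials of the irreducible factors of $F$ span a subspace of $V^*$ whose dimension is the transcendence degree of these factors.
\end{enumerate}

\subsection{Roots and clusters}

Let $\Gamma$ be the smooth projective curve whose function field is the splitting field of $F(x,y,s^0)$ over $\C(x)$, and let $N$ be the degree of $x:\Gamma\to\mathbb P^1$. Denote the roots by $y_\gamma\in\C(\Gamma)$, for $\gamma\in\cR$.

Blowing up the point $(0:1:0)$ of the projective closure of $\Pi$ gives a surface ruled over the $x$-line. Let $X_0$ be its base change to $\Gamma$. We write $H$ for the pullback of the class of a line, on $X_0$ and on every surface above it. Thus $H$ is nef and $H^2=N$. Each root defines a section $y=y_\gamma$ of class $H$. By (G1), these sections do not meet over $x=\infty$.

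Let $\zeta\in\Gamma$ lie over $x_0\in\C$ with ramification index $e$. Choose a local coordinate $\varpi$ with $x-x_0=\varpi^e$. A \emph{cluster of level $k\ge1$} at $\zeta$ is a congruence class modulo $\varpi^k$ that contains at least two roots. We treat it as a set of roots labelled by $(\zeta,k)$.

The clusters form a forest. We write $q'\preceq q$ if $q'$ is $q$ or an ancestor of $q$. Clusters of level one are points of $X_0$, and we call them \emph{points}. We say that $q$ is \emph{over} the point $p$ if $p\preceq q$. Two sections have intersection number $N$, so
\begin{equation}\label{eq:bezout}
\text{any two distinct roots lie together in exactly $N$ clusters.}
\end{equation}

A point is \emph{mixed} if it contains roots of two different $F_i$, and \emph{pure} otherwise. The same words apply to the clusters over it. The hypothesis of Theorem~\ref{thm:main} will be used only through the following fact:
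\begin{equation}\label{eq:three}
\text{every mixed point contains at least three roots.}
\end{equation}
Since each $F_i$ has at most $d$ roots, \eqref{eq:bezout} gives
\begin{equation}\label{eq:pure}
\sum_{q\ni\gamma,\ q\text{ pure}}(|q|-1)\le(d-1)N\qquad\text{for every }\gamma\in\cR .
\end{equation}

By (G2), the roots in a mixed point $p$ are congruent modulo $\varpi^e$. The clusters over $p$ of levels $1,\dots,e$ therefore contain the same roots as $p$. We call these clusters \emph{shallow}, and the other mixed clusters \emph{deep}.

The clusters are the infinitely near points at which sections meet. Let $X\to X_0$ be obtained by blowing up all of them, in order of level. Denote by $E_q$ and $\bar E_q$ the total and strict transforms of the exceptional curve of $q$. Denote by $C_\gamma$ the strict transform of the section $y=y_\gamma$. The curves $\bar E_q$ and $C_\gamma$ have simple normal crossings, and the $C_\gamma$ are disjoint. The classes $E_q$ are orthogonal to each other and to $H$, and
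\[
E_q^2=-1,\qquad C_\gamma\equiv H-\sum_{q\ni\gamma}E_q .
\]
For $Z=\sum z_qE_q$, the coefficient of $\bar E_q$ in $Z$ is $Z(q)=\sum_{q'\preceq q}z_{q'}$. Also $Z\cdot\bar E_q=-z_q+\sum z_{q'}$, where the sum is over the children of $q$.

Let $\ord_q$ be the order of vanishing along $\bar E_q$. Then $\ord_q\varpi=1$, and $\ord_q(y-y_\gamma)$ is the number of clusters $q'\preceq q$ that contain $\gamma$. For a mixed point $p$, let $S_p$ be the sum of the $E_q$ over the shallow clusters $q$ over $p$. Thus $S_p^2=-e$, and $S_p(q)=\min(k,e)$ for every cluster $q$ of level $k$ over $p$.

\subsection{Displacements of the roots}

For a root $\gamma$ of $F_i$, put
\[
u_\gamma=\frac{\dd F_i}{\partial_yF_i}(x,y_\gamma,s^0)\in V^*\otimes\C(\Gamma).
\]
If $Y_\gamma(x,s)$ is the local continuation of $y_\gamma$ as a root of $F$, then $u_\gamma$ is the value of $\dd(y-Y_\gamma)$ at $s=s^0$. The function $u_\gamma$ is regular at those points of $\Gamma$ where $\gamma$ lies in no cluster, including the points over $\infty$. If $\gamma$ lies in a pure point at $\zeta$, then $u_\gamma$ has a pole at $\zeta$ of order at most $\sum(|q|-1)$, summed over the clusters $q\ni\gamma$ at $\zeta$. The next lemma describes the mixed points.

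\begin{lemma}\label{lem:structure}
Let $p$ be a mixed point at $\zeta$. The functions $u_\gamma$, $\gamma\in p$, are regular at $\zeta$. There is a constant $\tau=\tau_p\in V^*$ such that, for distinct $\gamma,\gamma'\in p$,
\begin{equation}\label{eq:lip}
u_\gamma-u_{\gamma'}=(y_\gamma-y_{\gamma'})\,(\omega\varpi^{-e}\tau+\sigma).
\end{equation}
Here $\omega$ is a unit at $\zeta$ and $\sigma$ is a $V^*$-valued function regular at $\zeta$, both depending on the pair. Moreover, for each irreducible factor $f$ of $F$,
\begin{equation}\label{eq:dlog}
\frac{\dd f}{f}-\sum_{\gamma\in p,\ \gamma\text{ a root of }f}\frac{u_\gamma}{y-y_\gamma}\quad\text{is regular at }p .
\end{equation}
\end{lemma}

\begin{proof}
Take $\xi$ from (G3), and put $z=x-\xi(s)$. The roots of $F$ are distinct for $z\ne0$, and their monodromy around $z=0$ has order $e$. They are bounded, so they are holomorphic functions $Y_\gamma(\varpi,s)$, where $\varpi^e=z$. Let $\tau$ be the value of $\dd z$ at $s^0$. On $\Pi$ we have
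\[
u_\gamma=\dd y-\frac{\dd y_\gamma}{\dd x}\,\tau-\partial_sY_\gamma\,\dd s,
\]
which is regular at $\zeta$ by (G2).

The difference $Y_\gamma-Y_{\gamma'}$ vanishes exactly on $\varpi=0$. It therefore equals $\varpi^{k'}\upsilon$, with $k'\ge1$ and $\upsilon$ a unit. Its logarithmic differential is
\[
\Big(k'+\frac{\varpi\,\partial_\varpi\upsilon}{\upsilon}\Big)\frac{\dd z}{ez}+\frac{\partial_s\upsilon}{\upsilon}\,\dd s,
\]
and this gives \eqref{eq:lip}. Finally, by Weierstrass preparation, $f$ is a unit in $(x,y,s)$ times the product of the $y-Y_\gamma$ over its roots in $p$. This gives \eqref{eq:dlog}.
\end{proof}

We will often use the following consequence of \eqref{eq:lip}. Let $q$ be a cluster of level $k$ over $p$, and let $0\le\beta\le1$. Let $v$ be a $V$-valued function that is regular along $\bar E_q$ and satisfies $\ord_q\tau(v)\ge\beta\min(k,e)$. If $\gamma,\gamma'\in p$ are congruent modulo $\varpi^{k'}$, where $k'\ge e$, then
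\begin{equation}\label{eq:compare}
\ord_q\big(u_\gamma(v)-u_{\gamma'}(v)\big)\ge\beta\min(k,e)+k'-e .
\end{equation}

\section{Choosing the weights}\label{sec:weights}

\subsection{The polarization}

Consider weights $a\in[0,\frac12]^{\cR}$. Put $A=\sum_\gamma a_\gamma$ and $w_q=\sum_{\gamma\in q}a_\gamma$. A mixed cluster is \emph{heavy} if $w_q>16$, and \emph{light} otherwise. Ancestors of heavy clusters are heavy. We may therefore factor $X\to X'\to X_0$, where $X'$ is obtained by blowing up only the heavy clusters. Put $\Eh=\sum_{q\text{ heavy}}E_q$ and
\begin{equation}\label{eq:P}
P=(1+A)H-\sum_{q\text{ heavy}}(w_q-16)E_q\equiv H+\sum_\gamma a_\gamma C_\gamma+16\Eh+\sum_{q\text{ not heavy}}w_qE_q .
\end{equation}
The class $P$ is pulled back from $X'$ and depends continuously on $a$.

The class $P-H$ is nef. To see this, note that it is a nonnegative combination of the curves $\bar E_q$ and $C_\gamma$. It meets $\bar E_q$ nonnegatively because the children of $q$ are disjoint subsets of $q$. By \eqref{eq:bezout}, it meets $C_\gamma$ in at least
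\[
AN-\sum_{q\ni\gamma}(w_q-a_\gamma)=a_\gamma N\ge0 .
\]
Define
\[
\eta=P\cdot H=(1+A)N,\qquad h_\gamma=P\cdot C_\gamma>0,\qquad h(\cS)=\sum_{\gamma\in\cS}h_\gamma .
\]
Intersecting \eqref{eq:P} with $P$ gives
\begin{equation}\label{eq:Psquare}
P^2=\eta+\sum_\gamma a_\gamma h_\gamma+16\,P\cdot\Eh .
\end{equation}

\subsection{The bundles}

Let $\cV\subseteq V\otimes\cO_X$ consist of the sections $v$ that satisfy
\begin{equation}\label{eq:V}
\ord_q\tau(v)\ge\min(k,e),\qquad\ord_qu_\gamma(v)\ge k\quad(\gamma\in q)
\end{equation}
for every mixed cluster $q$, where $k$ is the level of $q$. This sheaf does not depend on $a$. Let $\cV'\subseteq V\otimes\cO_{X'}$ be defined by the same conditions for the heavy clusters only.

\begin{claim}\label{cla:base}
The sheaf $\cV'$ is a vector bundle. It satisfies $\nu(\cV')\ge-2\,\#\{\text{heavy clusters}\}$ and $-c_1(\cV')\cdot P\le2P\cdot\Eh$.
\end{claim}

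\begin{proof}
First take the kernel of the maps $\tau_p:V\otimes\cO_{X'}\to\cO_{S_p}$ for the heavy points $p$. Note that $\sum S_p\le\Eh$. Next, at each point of $\Eh$, take the highest cluster whose curve passes through that point, and use $u_\gamma$ for any root $\gamma$ in it. By \eqref{eq:compare} with $\beta=1$, these functionals patch to a map from the first kernel to $\cO_{\Eh}$. The kernel of this map is $\cV'$. Now apply Lemma~\ref{lem:kernel} twice, with $L=0$.
\end{proof}

Let $K=\C(X)$. From now on a \emph{subspace} is a $K$-subspace $U$ of $V_K=V\otimes K$. Put
\[
\deg U=c_1(U\cap\cV)\cdot P=c_1(U\cap\cV')\cdot P\le0 .
\]
The two expressions agree because $P$ comes from $X'$. We say that $U$ is \emph{tangent} to $\gamma$ if $u_\gamma(v)$ vanishes along $C_\gamma$ for every $v\in U$ that is regular along $C_\gamma$. Let $\cB(U)$ be the set of such roots. It shrinks as $U$ grows, and $\cB(0)=\cR$. For $0\le t\le1$, define
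\[
\Phi_t(U)=-\deg U+\eta\codim U+t\,h(\cR\setminus\cB(U)).
\]

\begin{claim}\label{cla:submodular}
Each $\Phi_t$ is submodular and attains its minimum. As $a$ and $t$ vary, the triple $(c_1(U\cap\cV),\dim U,\cB(U))$ of a minimizer $U$ takes only finitely many values, where $c_1$ is taken up to numerical equivalence.
\end{claim}

\begin{proof}
Degrees are additive in exact sequences, and $(U\cap\cV)+(U'\cap\cV)\subseteq(U+U')\cap\cV$. Since $P$ is nef, $\Phi_0$ is submodular. The function $\Phi_1$ is obtained from $\Phi_0$ by replacing $\cV$ with the subsheaf on which each $u_\gamma$ vanishes along $C_\gamma$. So it is submodular too, and hence so is $\Phi_t=(1-t)\Phi_0+t\Phi_1$.

Write $-c_1(U\cap\cV)=M+Z$, where $M=-c_1(U\cap(V\otimes\cO_X))$ and $0\le Z\le n\sum_qE_q$. The Pl\"ucker coordinates of $U$ give a linear system in the class $M$ with no fixed curve, so $M$ is nef. If $\Phi_t(U)\le\Phi_t(0)=n\eta$, then
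\[
0\le M\cdot H\le M\cdot P\le n\eta\le n(1+|\cR|)N .
\]
Since $M^2\ge0$, the Hodge index theorem leaves only finitely many possibilities for $M$.
\end{proof}

By submodularity, the minimizers of $\Phi_t$ are closed under intersection. Let $T(t)$ be the smallest one. For $t<t'$, the function $\Phi_{t'}-\Phi_t$ is increasing in $U$, and therefore
\[
\Phi_{t'}(U\cap U')+\Phi_t(U+U')\le\Phi_t(U)+\Phi_{t'}(U').
\]
Taking $U=T(t)$ and $U'=T(t')$ shows that $T(t')\subseteq T(t)$. Thus $T(t)$ takes finitely many values. A value taken on an open interval is also a minimizer at both endpoints, by continuity. In particular $T(t)$ is right-continuous.

Let $T_0\supsetneq\dots\supsetneq T_l$ be the values of $T(t)$ on $[0,\frac12]$. They first appear at times $0=t_0<\dots<t_l\le\frac12$. Put $T_{-1}=V_K$, $T_{l+1}=0$ and $t_{l+1}=\frac12$. Then
\begin{equation}\label{eq:min}
T_j\text{ minimizes both }\Phi_{t_j}\text{ and }\Phi_{t_{j+1}}\qquad(0\le j\le l).
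\end{equation}
The \emph{layers} are $\cR_0=\cB(T_0)$ and $\cR_j=\cB(T_j)\setminus\cB(T_{j-1})$ for $1\le j\le l+1$. They partition $\cR$.

\begin{proposition}\label{pro:fixed}
The weights $a$ can be chosen so that $a_\gamma=t_j$ for all $j$ and all $\gamma\in\cR_j$.
\end{proposition}

\begin{proof}
Given $a$, define $a^*_\gamma=t_j$ for $\gamma\in\cR_j$. By Brouwer's theorem it is enough to show that $a\mapsto a^*$ is continuous.

Fix $a$, and let $t\in(0,\frac12)$ be different from all the $t_j$. Let $U$ be any minimizer of $\Phi_t$. The affine function $t'\mapsto\Phi_{t'}(U)-\Phi_{t'}(T(t))$ is nonnegative near $t$ and vanishes at $t$, so it is zero. Hence $h(\cB(U))=h(\cB(T(t)))$. As $U\supseteq T(t)$ and all $h_\gamma$ are positive, we get $\cB(U)=\cB(T(t))$.

By the finiteness in Claim~\ref{cla:submodular}, for weights close enough to $a$ every minimizer of $\Phi_t$ is also a minimizer for $a$. So $\cB(T(t))$ does not change under small changes of $a$. Now $\cB(T(t))=\{\gamma:a_\gamma^*\le t\}$, and only finitely many values of $t$ were excluded. Continuity follows.
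\end{proof}

We fix such weights for the rest of the proof. Let $\cT_j=T_j\cap\cV'$, a vector bundle on $X'$. For $0\le j\le l+1$, put
\[
\ell_j=\deg T_j-\deg T_{j-1}+t_j\,h(\cR_j).
\]
For $j\le l$, the inequality $\Phi_{t_j}(T_j)\le\Phi_{t_j}(T_{j-1})$ gives
\begin{equation}\label{eq:ell}
\ell_j\ge\eta\dim(T_{j-1}/T_j).
\end{equation}
Also $\ell_{l+1}\ge0$. Claim~\ref{cla:base} and \eqref{eq:Psquare} give
\begin{equation}\label{eq:total}
\ell_0\le-\deg V_K\le\frac{P^2}8,\qquad\sum_{j=0}^{l+1}\ell_j=-\deg V_K+\sum_\gamma a_\gamma h_\gamma\le P^2 .
\end{equation}

\section{The inequality for one layer}\label{sec:layer}

Fix $j$ with $1\le j\le l+1$. Write $t=t_j$, $\cB=\cB(T_{j-1})$ and $\cS=\cR_j$. For a cluster $q$, let $n_q=|q\cap\cS|$ and $b_q=|q\cap\cB|$. For a mixed cluster, define
\[
\kappa_q=\begin{cases}
0&\text{if $q$ is heavy, or shallow with $b_q\ge2$, or deep with $b_q\ge1$},\\
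2&\text{if $q$ is light and shallow, with $b_q=0$ and $n_q\ge2$},\\
1&\text{otherwise}.
\end{cases}
\]
Roughly, $\kappa_q$ counts the directions in which $T_{j-1}$ can still move the cluster. Put $\beta_q=\min(1,tn_q/\kappa_q)$, with $\beta_q=1$ when $\kappa_q=0$. The \emph{gain} of the layer at $q$ is
\begin{equation}\label{eq:gain}
g_{q,j}=\begin{cases}
2\beta_qtn_q-\kappa_q\beta_q^2-t^2n_q&\text{if $q$ is mixed},\\
-2(|q|-1)tn_q-t^2n_q&\text{if $q$ is pure}.
\end{cases}
\end{equation}

\begin{proposition}\label{pro:layer}
We have $\displaystyle\nu(\cT_{j-1})-\nu(\cT_j)+\sum_qg_{q,j}\le\frac{\eta\,\ell_j}{P^2}$.
\end{proposition}

To prove this we construct a sheaf between $\cT_j$ and $\cT_{j-1}$, on a cover, and apply \eqref{eq:bog} to its quotient by $\cT_j$. The construction works for every rational $t\in(0,\frac12]$, with $a$, $P$, $X'$ and the subspaces held fixed. At the end we let $t\to t_j$.

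\subsection{Some useful claims}

Call a mixed point $p$ \emph{lonely} if it is light and $n_p+b_p\le1$. Define numbers $\theta_q$ and $\psi_q$ by
\[
(\theta_q,\psi_q)=\begin{cases}
(1-|q|,\,0)&\text{if $q$ is pure},\\
(0,\,tn_q)&\text{if $q$ is over a lonely point},\\
(\beta_q,\,0)&\text{for other mixed $q$ that are shallow or have $\kappa_q=0$},\\
(0,\,\beta_q)&\text{for the remaining deep $q$}.
\end{cases}
\]
Put
\[
\Theta=\sum_q\theta_qE_q,\qquad\Psi=t\sum_{\gamma\in\cS}C_\gamma+\sum_q\psi_qE_q .
\]
If $\psi_q>0$, then $\theta$ vanishes on $q$ and on all its descendants. Consequently
\begin{equation}\label{eq:orth}
\Theta\cdot\bar E_q=0\quad\text{for every $\bar E_q$ in the support of $\Psi$},
\end{equation}
and every such $\bar E_q$ is contracted on $X'$.

Choose a Kawamata cover $\hat X\to X$ on which $\Theta$, $\Psi$ and all $\beta_pS_p$ become integral. Let $\rho:\hat X\to X'$ be the composite map. We keep the same names for pulled-back divisors. We divide all intersection numbers on $\hat X$, including $\nu$, by the degree of the cover. An inequality for $\ord_q$ on $\hat X$ is meant along every curve over $\bar E_q$, with the valuation normalized to extend $\ord_q$.

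\begin{claim}\label{cla:tangent}
Let $U$ be a subspace, let $p$ be a mixed point, and let $v$ be a local section of $U\cap\cV'$ at a point of $X'$ over $p$.
\begin{enumerate}
\item If this point lies on the strict transform of a root $\gamma\in\cB(U)$, then $u_\gamma(v)/(y-y_\gamma)$ is regular there.
\item If $p$ is heavy or contains two roots of $\cB(U)$, then the pullback of $\tau(v)$ to $X$ is a section of $\cO(-S_p)$.
\end{enumerate}
\end{claim}

\begin{proof}
Near the point in part 1, the divisor of $y-y_\gamma$ is the strict transform plus $k$ times the fiber. Here $k\ge0$ is the number of heavy clusters over $p$ that contain $\gamma$. The function $u_\gamma(v)$ vanishes on the strict transform by tangency, and to order $k$ on the fiber by \eqref{eq:V}.

For heavy $p$, part 2 is contained in \eqref{eq:V}. Suppose that $p$ is light and contains $\gamma,\gamma'\in\cB(U)$. Evaluate \eqref{eq:lip} on $v$, and restrict to $y=y_\gamma$. By part 1, the left side is divisible by $y_\gamma-y_{\gamma'}$. So the restriction of $\tau(v)$ is divisible by $\varpi^e$. Hence $\tau(v)\in(\varpi^e,y-y_\gamma)$, and both generators pull back to sections of $\cO(-S_p)$.
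\end{proof}

We now make the first modification of $\rho^*\cT_{j-1}$. At each mixed point $p$ that is not lonely and has $\kappa_p\ge1$, pass to the kernel of $\tau$ modulo $\cO(-\beta_pS_p)$. If $\kappa_p=2$, choose a root $\gamma_p\in p\cap\cS$, and pass also to the kernel of $u_{\gamma_p}$ modulo $\cO(-\beta_pS_p)$. Call the resulting bundle $\cT^\flat$.

By Lemma~\ref{lem:kernel}, each kernel lowers $\nu$ by at most $e\beta_p^2$. The $e$ shallow clusters over $p$ all have the same $\kappa$ and $\beta$. Therefore
\begin{equation}\label{eq:flat}
\nu(\cT^\flat)\ge\nu(\cT_{j-1})-\sum_{q}\kappa_q\beta_q^2 ,
\end{equation}
where the sum is over the shallow clusters that are not over a lonely point.

\begin{claim}\label{cla:orders}
Let $q$ be a cluster over a mixed point $p$ that is not lonely. Let $v$ be a local section of $\cT^\flat$, and let $\gamma,\gamma'\in q$. Then
\[
\ord_qu_\gamma(v)\ge\Theta(q),\qquad\ord_q\big(u_\gamma(v)-u_{\gamma'}(v)\big)\ge\Theta(q)+\Psi(q).
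\]
\end{claim}

\begin{proof}
Let $k$ be the level of $q$. We have $\ord_q\tau(v)\ge\beta_p\min(k,e)$. This holds by construction if $\kappa_p\ge1$, and by Claim~\ref{cla:tangent} if $\kappa_p=0$. So \eqref{eq:compare} applies with $\beta=\beta_p$. It gives the second inequality, because $\theta+\psi$ equals $\beta_p$ on shallow clusters and is at most $1$ on deep ones.

Let $q_0\preceq q$ be the highest cluster that is shallow or has $\kappa_{q_0}=0$, and let $k_0$ be its level. Then
\[
\Theta(q)=\beta_p\min(k,e)+\max(k_0-e,0)\le k_0 .
\]
By \eqref{eq:compare}, it is enough to prove the first inequality for one root of $q_0$. There are three cases.
\begin{enumerate}
\item Suppose that $q_0$ is heavy. Then it is the highest heavy cluster with $q_0\preceq q$. By \eqref{eq:V}, $u_\gamma$ takes values divisible by $\varpi^{k_0}$ on $\cV'$, near the image of the generic point of $\bar E_q$ in $X'$.
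\item Suppose that $q_0$ is light and contains a root $\gamma_0\in\cB$. Then $\bar E_q$ is contracted to a point of $X'$ on the strict transform of $\gamma_0$. Claim~\ref{cla:tangent} gives $\ord_qu_{\gamma_0}(v)\ge\ord_q(y-y_{\gamma_0})\ge k_0$.
\item In the remaining case $q_0$ is shallow and $\kappa_p=2$. The inequality for $\gamma_p$ was imposed in the construction of $\cT^\flat$.\qedhere
\end{enumerate}
\end{proof}

\subsection{The proof}

\begin{proof}[Proof of Proposition~\ref{pro:layer}]
We define a homomorphism $u:\cT^\flat\to\cO(-\Theta)|_\Psi$ locally along the support of $\Psi$.
\begin{itemize}
\item Over a lonely point that meets $\cS$, use $u_\gamma$ for its unique root $\gamma\in\cS$.
\item At any other point over a curve $C_\gamma$, use $u_\gamma$.
\item At the remaining points, use $u_\gamma$ for any root $\gamma$ of the highest cluster whose curve passes through the point.
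\end{itemize}
These functionals take values in $\cO(-\Theta)$. This follows from Claim~\ref{cla:orders} and, at pure points, from the bound on the poles of $u_\gamma$. They patch by the second inequality of the same claim. Let $\cT^\sharp=\ker u$.

The subspace $T_{j-1}$ is tangent to no root of $\cS$. So $u$ is surjective at the generic point of every curve over $C_\gamma$, for $\gamma\in\cS$. In the notation of Lemma~\ref{lem:kernel}, the divisor $Z''$ therefore lies over exceptional curves in the support of $\Psi$. Thus $Z''^2\le0$, and $\Theta\cdot Z''=0$ by \eqref{eq:orth}. The lemma gives
\[
\nu(\cT^\sharp)\ge\nu(\cT^\flat)+\Psi^2+2\Theta\cdot\Psi .
\]
We have $\Psi\equiv t|\cS|H-\sum_q(tn_q-\psi_q)E_q$. By \eqref{eq:bezout}, $|\cS|^2N\ge\sum_qn_q(n_q-1)$. Hence
\[
\Psi^2+2\Theta\cdot\Psi\ge\sum_q\Big(t^2n_q(n_q-1)-(tn_q-\psi_q)^2+2\theta_q(tn_q-\psi_q)\Big).
\]
The summand equals $2\theta_qtn_q-t^2n_q$ when $\psi_q=0$. It equals $2\psi_qtn_q-\psi_q^2-t^2n_q$ when $\theta_q=0$. Over a lonely point, both the summand and $g_{q,j}$ are zero. Combining this with \eqref{eq:flat} and \eqref{eq:gain}, we obtain
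\begin{equation}\label{eq:sharp}
\nu(\cT^\sharp)\ge\nu(\cT_{j-1})+\sum_qg_{q,j}.
\end{equation}

\medskip
\emph{The inclusion $\rho^*\cT_j\subseteq\cT^\sharp$.} Let $v$ be a local section of $\cT_j$, and recall that $\cB(T_j)=\cB\cup\cS$. The conditions defining $\cT^\sharp$ can be tested along curves. Along $C_\gamma$, for $\gamma\in\cS$, the function $u_\gamma(v)$ vanishes to order at least $1\ge t$. Over a lonely point with root $\gamma\in\cS$, the divisor $\Psi$ is $t$ times the divisor of $y-y_\gamma$, and part 1 of Claim~\ref{cla:tangent} applies.

Any other mixed point $p$ that meets $\cS$ is heavy or contains two roots of $\cB\cup\cS$. By Claim~\ref{cla:tangent}, $\tau(v)$ is then a section of $\cO(-S_p)$. So is $u_{\gamma_p}(v)$, when $\gamma_p$ is defined. Thus $v$ lies in $\cT^\flat$.

Given $q$ over $p$, let $k_1$ be the level of the highest cluster $q_1\preceq q$ that is heavy or meets $\cB\cup\cS$. Repeat cases 1 and 2 in the proof of Claim~\ref{cla:orders}, now with $\cB\cup\cS$ in place of $\cB$ and with $\beta=1$ in \eqref{eq:compare}. This gives $\ord_qu_\gamma(v)\ge k_1$ for $\gamma\in q$. Since $k_1\ge\Theta(q)+\Psi(q)$, the inclusion follows.

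\medskip
\emph{The quotient.} Let $\cT^+$ be the saturation of $\rho^*\cT_j$ in $\cT^\sharp$, and put $\cG=\cT^\sharp/\cT^+$. Outside finitely many points of $X'$, the sheaf $\cT_j$ is a subbundle of $\cT_{j-1}$. So $\cT^+=\rho^*\cT_j$ outside finitely many fibers. Lemma~\ref{lem:sat} and \eqref{eq:sharp} give
\begin{equation}\label{eq:G}
\nu(\cG)\ge\nu(\cT_{j-1})-\nu(\cT_j)+\sum_qg_{q,j}.
\end{equation}

The torsion-free sheaf $\cG$ and the class $P$ are invariant under the Galois group of $\hat X\to X$. By uniqueness, so is the Harder-Narasimhan filtration of $\cG$. The terms of this filtration therefore come from subspaces $U$ with $T_j\subseteq U\subseteq T_{j-1}$.

Among the curves that are not contracted on $X'$, our modifications affect only those over the $C_\gamma$ with $\gamma\in\cS$. There they lower the first Chern class belonging to $U$ by $tC_\gamma$ if $\gamma\notin\cB(U)$, and leave it unchanged otherwise. The saturated subsheaf of $\cG$ belonging to $U$ thus has degree
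\[
\delta(U)=\deg U-\deg T_j-t\,h(\cS\setminus\cB(U))=\Phi_t(T_j)-\Phi_t(U)-\eta\dim(U/T_j).
\]

Consider these numbers at $t=t_j$. Then $\delta(T_{j-1})=-\ell_j$. We have $\delta(U)\le0$, by \eqref{eq:min} if $j\le l$, and because $\deg U\le0=\deg T_j$ if $j=l+1$. Since $T_{j-1}$ minimizes $\Phi_{t_j}$, we also have
\[
\delta(T_{j-1})-\delta(U)\ge-\eta\dim(T_{j-1}/U).
\]
For rational $t$, each $\delta(U)$ differs from its value at $t_j$ by at most $|t-t_j|\,h(\cR)$. So as $t\to t_j$, all Harder-Narasimhan slopes of $\cG$ lie in $[-\eta-o(1),o(1)]$, and the degree of $\cG$ tends to $-\ell_j$. By \eqref{eq:bog},
\[
\nu(\cG)\le\frac{\eta\,\ell_j}{P^2}+o(1).
\]
The gains are continuous in $t$, so the proposition follows from \eqref{eq:G}.
\end{proof}

\section{Sylvester-Gallai theorem for polynomials of degree $d$}\label{sec:SG}

We prove the two inequalities announced in the introduction, and then combine them.

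\subsection{The transcendence degree is at most $2P^2/\eta$}

\begin{proposition}\label{pro:trdeg}
The irreducible factors of $F$ have transcendence degree at most $2P^2/\eta$.
\end{proposition}

\begin{proof}
Let $\cT\subseteq\cT_l$ be the subsheaf on which every $u_\gamma$ vanishes along the strict transform of $\gamma$. Its degree is $\deg T_l-h(\cR_{l+1})\ge-2\ell_{l+1}$.

Let $f$ be an irreducible factor of $F$. For a constant vector $v$, the function $\dd f(v)/f$ is homogeneous of degree $-1$. So $\dd f/f$ defines a rational map $\cT\to\cO_{X'}(-H)$. We claim that this map is regular. Poles can occur only along the strict transforms of roots and along the heavy exceptional curves.

Along a strict transform there is at most a simple pole, and its residue $u_\gamma(v)$ is zero. Now let $q$ be a heavy cluster of level $k$ over $p$. By \eqref{eq:dlog}, it is enough to show that
\[
\ord_qu_\gamma(v)\ge\ord_q(y-y_\gamma)\qquad\text{for all }\gamma\in p.
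\]
For $\gamma\in q$ this is \eqref{eq:V}. For $\gamma\notin q$, put $k'=\ord_q(y-y_\gamma)$, so that $e\le k'<k$. Comparing $\gamma$ with a root of $q$, by \eqref{eq:compare} with $\beta=1$, gives $\ord_qu_\gamma(v)\ge k'$. This proves the claim.

Taking all the factors together gives a map from $\cT$ to a direct sum of copies of $\cO(-H)$. Let $r$ be its rank. The image has degree at most $-r\eta$, and the kernel has degree at most $0$. Hence $r\eta\le2\ell_{l+1}$. By (G4), the transcendence degree is at most $r+\codim T_l$. Finally, \eqref{eq:ell} and \eqref{eq:total} give
\[
\eta\,(r+\codim T_l)\le2\ell_{l+1}+\sum_{j\le l}\ell_j\le2P^2 .\qedhere
\]
\end{proof}

\subsection{Counting intersections}

For a cluster $q$, let $\pi_q=\sum a_\gamma a_{\gamma'}$, summed over the ordered pairs of distinct roots in $q$. Let $g_q=\sum_{j=1}^{l+1}g_{q,j}$. The next claim is where the Sylvester-Gallai hypothesis enters.

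\begin{claim}\label{cla:light}
Every light cluster satisfies $\pi_q\le32g_q$.
\end{claim}

\begin{proof}
Let $\pi_{q,j}$ be the part of $\pi_q$ that comes from pairs whose higher layer is $\cR_j$. Then $\pi_{q,0}=0$. Fix $j\ge1$ and use the notation of Section~\ref{sec:layer}. If $n_q=0$ then $\pi_{q,j}=g_{q,j}=0$, so assume that $n_q\ge1$. Put $\alpha=tn_q\le16$. Roots in lower layers have weight at most $t$, and $w_q\le16$. Hence
\[
\pi_{q,j}\le32\alpha\qquad\text{and}\qquad\pi_{q,j}\le t^2n_q(n_q-1+2b_q).
\]
We show that $g_{q,j}\ge0$, and that $\pi_{q,j}\le\frac{64}3g_{q,j}$ unless $q$ is shallow and $n_q+b_q\le2$.
\begin{enumerate}
\item If $\kappa_q=0$, then $g_{q,j}=(2-t)\alpha\ge\frac32\alpha$, which suffices.
\item If $1\le\kappa_q\le\alpha$, then $b_q\le1$. So $\pi_{q,j}\le\alpha(\alpha+\frac12)$, while $g_{q,j}\ge\frac32\alpha-\kappa_q$. The inequality $\alpha(\alpha+\frac12)\le\frac{64}3(\frac32\alpha-\kappa_q)$ holds at $\alpha=\kappa_q$ and at $\alpha=16$. By convexity it holds in between.
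\item If $\alpha<\kappa_q$, then $g_{q,j}=t^2n_q(n_q/\kappa_q-1)\ge0$. For deep $q$ we have $b_q=0$ and $\pi_{q,j}=g_{q,j}$. For shallow $q$ with $b_q=1$ and $n_q\ge2$, we get $\pi_{q,j}\le3g_{q,j}$. For shallow $q$ with $b_q=0$ and $n_q\ge3$, we get $\pi_{q,j}\le4g_{q,j}$.
\end{enumerate}
The excluded layers involve only the first two roots of $q$, when the roots are ordered by layer. A shallow cluster has at least three roots, by \eqref{eq:three}, and these two have the smallest weights. So the excluded layers contribute at most $\pi_q/3$. Thus $\frac23\pi_q\le\frac{64}3g_q$.
\end{proof}

\begin{proposition}\label{pro:volume}
We have $P^2\le161\,d\,\eta$.
\end{proposition}

\begin{proof}
Put
\[
G=\sum_{q\text{ light}}g_q+\sum_{q\text{ heavy}}(g_q-2).
\]
We first bound $P^2$ in terms of $G$. By \eqref{eq:P} and \eqref{eq:bezout},
\[
P^2=(1+2A)N+N\sum_\gamma a_\gamma^2+\sum_q\pi_q-\sum_{q\text{ heavy}}(w_q-16)^2 .
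\]
The first term is at most $2\eta$. By \eqref{eq:pure} and $a_\gamma\le\frac12$, the second term and the pure clusters together contribute at most $\frac d2\eta$. For a heavy cluster we have $g_q-2\ge\frac32w_q-2\ge w_q$, and so
\[
\pi_q-(w_q-16)^2\le32w_q\le32(g_q-2).
\]
With Claim~\ref{cla:light}, this gives
\begin{equation}\label{eq:first}
P^2\le\Big(2+\frac d2\Big)\eta+32G .
\end{equation}

We now bound $G$. Sum Proposition~\ref{pro:layer} over $j$, and use \eqref{eq:total}:
\[
\nu(\cT_0)+\sum_qg_q\le\eta .
\]
Since $T_0$ minimizes $\Phi_0$, every subsheaf of $\cV'/\cT_0$ has degree at most $0$. This quotient is torsion-free of degree $-\ell_0$. So \eqref{eq:bog} and \eqref{eq:total} give $\nu(\cV'/\cT_0)\le\ell_0^2/P^2\le P^2/64$. By Claim~\ref{cla:base},
\[
\nu(\cT_0)\ge-2\,\#\{\text{heavy clusters}\}-\frac{P^2}{64}.
\]
For a pure cluster, $g_q\ge-\frac52(|q|-1)w_q$. By \eqref{eq:pure}, the pure clusters contribute at least $-\frac52(d-1)\eta$ in total. Therefore
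\[
G\le\frac{P^2}{64}+\Big(\frac52d-\frac32\Big)\eta .
\]
Substituting this in \eqref{eq:first} gives $P^2\le\frac12P^2+(\frac{161}2d-46)\eta$.
\end{proof}

\subsection{The proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Propositions~\ref{pro:trdeg} and~\ref{pro:volume}, the transcendence degree is at most $2P^2/\eta\le322d$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:span}]
Consider the original forms, and let $r\le322d$ be their transcendence degree. At a generic point $z\in\C^n$, the differential of the map $(F_1,\dots,F_m)$ has rank $r$. By Euler's formula, its kernel does not contain $z$. Choose a linear complement $W$ of this kernel with $z\in W$.

The image of $W$ is dense in the image of $\C^n$. Hence restriction to $W$ is injective on $\C[F_1,\dots,F_m]$. The span of the forms therefore embeds in the space of polynomials of degree at most $d$ in $r$ variables. This space has dimension
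\[
\binom{r+d}d\le\binom{323d}d\le(323\cdot2.72)^d<900^d .\qedhere
\]
\end{proof}

\section{Optimality and the Edelstein-Kelly conjecture}\label{sec:examples}

\begin{proof}[Proof of Theorem~\ref{thm:optimal}]
The upper bounds follow from Theorem~\ref{thm:main}. For the lower bound, take the variables $x_1,\dots,x_{d+1}$ together with the three forms
\[
G_c=\sum_{i=1}^{d+1}(c+i)\prod_{k\ne i}x_k,\qquad c\in\{0,1,2\}.
\]
Each $G_c$ has degree $d$ and is linear in $x_1$. As a polynomial in $x_1$, its constant term is a monomial, and no variable divides its leading coefficient. So $G_c$ is irreducible. No two of the $d+4$ forms are proportional.

Every $G_c$ lies in $(x_i,x_k)$ for $i\ne k$. Modulo $x_i$, the three forms $G_c$ are nonzero multiples of the same monomial, so $G_{c'}\in(x_i,G_c)$ for all $c,c'$. Finally, $G_0+G_2=2G_1$. Thus the hypothesis of Conjecture~\ref{con:sg} holds, and so does the product hypothesis. The transcendence degree is $d+1$.
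\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ek}]
It is enough to treat $d=3$. For any $M\ge1$, let
\[
\cF_1=\{x\},\qquad\cF_2=\{y\},\qquad\cF_3=\{x^3+y^3+xyz_i:1\le i\le M\}.
\]
The $i$th cubic is linear in $z_i$, with coprime coefficients $xy$ and $x^3+y^3$, so it is irreducible. Any two forms from different sets have the common zero set $\{x=y=0\}$, and all the forms vanish on this set. The hypothesis of Conjecture~\ref{con:ek} therefore holds. But the forms generate the field $\C(x,y,z_1,\dots,z_M)$, which has transcendence degree $M+2$.
\end{proof}

The example does not depend on two of the sets being singletons. One may take for $\cF_1$ and $\cF_2$ any two nonempty sets of linear forms in $x,y$, with $d-1$ pairwise independent members in all. Let $\Lambda$ be the product of these members. Then take $\cF_3=\{g+z_i\Lambda\}$, where $g$ is a binary form of degree $d$ that is coprime to $\Lambda$.

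\section{Conclusions and future research}\label{sec:conclusion}

We have determined the order of growth of the algebraic rank in Gupta's Sylvester-Gallai conjecture, and the degrees in which its colored version holds. Three questions remain.

The first concerns the linear span. The example in Section~\ref{sec:examples} has a span of dimension linear in $d$, while Corollary~\ref{cor:span} is exponential in $d$. We have not closed this gap. We expect that a polynomial bound holds.

The second concerns the constant $322$, which is surely far from optimal. In particular, our argument does not give the best constant for quadratics. It would be interesting to know whether $\lambda(d)/d$ tends to $1$.

The third is to find the right colored statement. In our counterexamples two of the three sets have total degree less than $d$. It is natural to ask whether the bound $O(d)$ holds once these sets are large enough compared with $d$.

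\end{document}
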